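\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\Dhat{{\hat\Delta}}
\newcommand\B{{\mathcal B}}
\newcommand\BB{{\mathbf B}}
\newcommand\KK{{\mathcal K}}
\newcommand\NN{{\mathcal N}}
\newcommand\OO{{\mathcal O}}
\newcommand\RR{{\mathcal R}}
\newcommand\TT{{\mathcal T}}
\newcommand\U{{\mathcal U}}
\newcommand\g{{\mathfrak g}}
\newcommand\bb{{\mathfrak b}}
\newcommand\C{{\mathbb C}}
\newcommand\DD{{\mathbb D}}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\Z{{\mathbb Z}}
\newcommand\sa{{\mathsf a}}
\newcommand\sbb{{\mathsf b}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\wt{\operatorname{wt}}
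\newcommand\eps{\varepsilon}
\newcommand\enu[1]{\smallskip\newline\makebox[8mm][l]{\rm(#1)}}

\begin{document}

\title[Quantum symmetric spaces]{The orbit method and K-theory for quantum symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K$ be the fixed point group of an involution of a simply connected semisimple compact Lie group $G$. For $0<q<1$ we classify the irreducible representations of the C$^*$-algebra $C(K_q\backslash G_q)$ of the corresponding quantum symmetric space, and we prove that its spectrum is homeomorphic to the space of symplectic leaves of $K\backslash G$. We construct a finite composition series whose building blocks correspond to the orbits of the associated noncompact real form on the flag variety. We then show that $C(K_q\backslash G_q)$ is canonically KK-equivalent to $C(K\backslash G)$. The proofs are the same for all symmetric pairs.
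\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Soibelman~\cite{So}, the irreducible representations of the quantized function algebra $C(G_q)$ are parametrized by the symplectic leaves of the Poisson--Lie group~$G$. Whether this orbit method extends to quantum homogeneous spaces is an old question, raised for instance in~\cite{DS}. It has a complete answer when the stabilizer is a Poisson--Lie subgroup. Building on \cite{So,DS,Na}, Neshveyev and Tuset~\cite{NT} proved that in this case the spectrum is homeomorphic to the leaf space and that the quantized algebra is KK-equivalent to the classical one. Most symmetric spaces are not of this kind. Their stabilizers are only coisotropic and are quantized by coideals rather than by quantum subgroups \cite{No,L1}, and their leaves are governed by orbits of a noncompact real form rather than by Schubert cells~\cite{FL}. Harmonic analysis on quantum symmetric spaces is well developed \cite{No,L2}, but to our knowledge their C$^*$-algebras have been analyzed only in special cases. These include the Podle\'s spheres \cite{P,Sh}, the quantum Euclidean spheres~\cite{HL}, and the complex Grassmannians, through the work of De Commer and Moore on the reflection equation algebra of type~A \cite{DCMo,Mo}.

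Here we settle the question for all simply connected compact symmetric spaces $K\backslash G$, $K=G^\theta$, and all $0<q<1$. The irreducible representations of $C(K_q\backslash G_q)$ correspond to the points at which the Cartan embedding $Kg\mapsto\theta(g)^{-1}g$ meets the normalizer of the maximal torus (Theorem~\ref{treps}). For $SO(n)\backslash SU(n)$, for example, these are the symmetric monomial matrices in $SU(n)$. Every symplectic leaf contains exactly one such point, and the resulting bijection between leaves and representations is a homeomorphism (Theorem~\ref{ttop}). Moreover, the quantization does not change the KK-class (Theorem~\ref{tKK}).

In Section~\ref{s1} we collect the classical geometry. It rests on the description of the leaves by Foth and Lu~\cite{FL} and on a rank one analysis in the style of Richardson and Springer~\cite{RS}.

In Section~\ref{s2} we define $C(K_q\backslash G_q)$ by means of the universal K-matrix of Balagovi\'c and Kolb~\cite{BK}, in the form given to it by De Commer and Matassa~\cite{DCM}. We list the three properties of the K-matrix that we use. Our theorems hold for every family with these properties.

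The classification occupies Section~\ref{s3}. As in~\cite{So}, representations are built from characters by tensoring with representations of $C(SU_q(2))$ and are recognized by their vacuum vectors. The invariant we attach to a vacuum vector is a version of the shape of~\cite{DCMo}. Two difficulties arise that are absent for Poisson stabilizers. A tensor product may split even when the dimension of the leaf grows, and the same leaf can be reached along words that represent different elements of the Weyl group. Both are handled by a rigidity argument. The vacuum states turn out to be analytic in $q$ up to and including $q=1$, and an analytic family of vacuum states is determined by its shape.

The composition series is obtained in Section~\ref{s4}. In Section~\ref{s5} we find a recursion that computes closures both in the spectrum and in the leaf space. It refines the recursion of~\cite{RS} for the Bruhat order, which does not distinguish a leaf from its translates by the torus.

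Section~\ref{s6} deals with K-theory. Like Nagy~\cite{Na} and Neshveyev--Tuset~\cite{NT}, we reduce to a single leaf. A leaf is no longer parametrized by a product of disks, but it is covered by an open subset of one, and the point is that the degree of this covering equals a multiplicity of representations.

\section{Symplectic leaves of symmetric spaces}\label{s1}

Let $G$ be a simply connected semisimple compact Lie group with maximal torus $T$, Weyl group $W=N(T)/T$, simple roots $\alpha_i$, fundamental weights $\omega_i$ and weight lattice~$P$. Put $\rho=\sum_i\omega_i$, and write $\nu\le\nu'$ if $\nu'-\nu$ is a sum of positive roots. Short roots have square length~$2$. Let $G_\C=GAN$ be the Iwasawa decomposition, $g\mapsto g^*$ the antiholomorphic extension of the inversion on $G$, and $N^-=N^*$. We give $G$ the standard Poisson structure, see \cite[Section~1]{NT}.

Let $G_i\cong SU(2)$ and $N_i\subset N$ be the subgroups defined by $\alpha_i$, and put $T_i=G_i\cap T$. The matrices in $G_i$ with negative lower left entry form an open disk $D_i$ centered at $n_i=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. This disk is a symplectic leaf of $G$ with boundary $T_i$, it meets every nontrivial left or right coset of $T_i$ in $G_i$ once, and
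\begin{equation}\label{edress}
AN\,D_i=D_i\,AN=N_in_iAN.
\end{equation}

Let $\theta$ be an involution of $G$. The group $K=G^\theta$ is connected. After a conjugation we may assume that $\theta$ is in \emph{Satake position}: $\theta(T)=T$, and for every $i$ either $\theta\alpha_i<0$ or $\theta$ is trivial on $G_i$. Equivalently, $T$ is maximally split and the positive system is compatible with an ordering of the restricted roots. Any two such choices of a torus and a positive system are $K$-conjugate \cite[Chapter~VI]{Kn}.

Write $\theta=\Ad(x_0^{-1})\tau$, where $\tau$ is a diagram automorphism and $x_0\in N(T)$. Then $\tau^2=\iota$, and $c=(\tau(x_0)x_0)^{-1}$ is central. Let $G_\C$ act on itself on the right by $z\cdot g=\tau(g)^*zg$, and put
$$
M=x_0\cdot G\cong K\backslash G,\qquad X=M\cap N(T).
$$
For $z\in M$ we have $\tau(z)z=c^{-1}$. The automorphism $\theta_z=\Ad(z^{-1})\tau$ is an involution, and for $g\in G$
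\begin{equation}\label{ecartan}
z\cdot g=z\,\theta_z(g)^{-1}g,\qquad \theta_{z\cdot g}=\Ad(g^{-1})\,\theta_z\Ad(g).
\end{equation}
The stabilizer $G^z$ of $z$ in $G_\C$ is a connected real form, and $G^z\cap G$ is a maximal compact subgroup of it. For $x\in X$ let $w_x$ be the class of $x$ in $W$. On weights, $\theta_x$ acts as $\tau w_x=w_x^{-1}\tau$.

By \cite{FL} the Poisson structure of $G$ descends to $M$, and the symplectic leaves of $M$ are the images of the $G^{x_0}$-orbits in $G_\C/AN\cong G$. In other words, they are the nonempty intersections of $M$ with $AN$-orbits.

\begin{lemma}\label{lleaves}
The leaves of $M$ are the sets $\Sigma_x=M\cap(x\cdot AN)=M\cap N^-xAN$, $x\in X$. They are pairwise distinct and contractible, and $X$ is a finite union of $T$-orbits.
\end{lemma}

\bp The group $G^{x_0}$ has finitely many orbits on $G_\C/TAN$, and each of them contains the class of some $g\in G$ for which $gTg^{-1}$ is $\theta$-stable~\cite{M}. For such $g$ we have $x_0\cdot g\in X$. So every leaf meets~$X$. Since $x\cdot AN\subset N^-xAN$, and the sets $N^-xAN$, $x\in N(T)$, are disjoint by the Bruhat decomposition, everything except contractibility follows.

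The set of $b\in AN$ with $x\cdot b\in M$ is $AN\cap G^xG\cong G^x/(G^x\cap G)$, which is contractible. It is a principal bundle over $\Sigma_x$ with structure group $AN\cap G^x$. This group has finitely many components and no nontrivial compact subgroups, so it is contractible too.
\ep

We call $i$ an \emph{ascent} of $x\in X$ if $\theta_x\alpha_i<0$. An ascent is \emph{real} if $\theta_x\alpha_i=-\alpha_i$, and \emph{complex} otherwise. We call $i$ \emph{compact} for $x$ if $\theta_x$ is trivial on $G_i$, and a \emph{descent} of $x$ in the remaining cases. Put
$$
[x]_i=X\cap(x\cdot G_i).
$$
If $i$ is compact, then $x\cdot G_i=\{x\}$.

Suppose that $\theta_x\alpha_i=\pm\alpha_i$ and $i$ is not compact. Then $\theta_x=\Ad J$ on $G_i$ for a traceless $J\in G_i$, and $x\cdot g=xJ^{-1}(g^{-1}Jg)$ for $g\in G_i$. This identifies $x\cdot G_i$ with the $2$-sphere of traceless elements of $SU(2)$. The subset $[x]_i$ consists of the antidiagonal matrices, which form the \emph{equator}, and of the two diagonal ones, the \emph{poles}. The equator is a $T_i$-orbit on which $i$ is a real ascent. The poles are $T_i$-fixed and have $i$ as a descent.

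For an ascent $i$ of $x$ let $x*i$ be the set $\{x\cdot n_i\}$ if $i$ is complex, and the set of the two poles if $i$ is real. With $j=\tau(i)$, for $y\in x*i$ we have
\begin{equation}\label{ewprime}
w_y=s_jw_xs_i\ \ \text{(complex case)},\qquad w_y=s_jw_x=w_xs_i\ \ \text{(real case)}.
\end{equation}
The length of $w_y$ is $\ell(w_x)-2$ and $\ell(w_x)-1$, respectively.

\begin{lemma}\label{lrankone}
We have:
\enu{i} if $i$ is an ascent of $x$, then $x\cdot\bar D_i\subset(x\cdot T_i)\cup\bigcup_{y\in x*i}\Sigma_y$; for every $y\in x*i$ the closure of $\Sigma_y$ contains $x\cdot T_i$, and there is exactly one $g\in D_i$ with $x\cdot g=y$;
\enu{ii} if $i$ is an ascent of $x$, then $[x]_i$ consists of the set $x\cdot T_i$, on which $i$ is an ascent, and of the sets $(x\cdot t)*i$, $t\in T_i$, on which $i$ is a descent; every point with descent $i$ arises in this way;
\enu{iii} every point of $X$ is reached from a point of $x_0\cdot T$ by a sequence of ascents.
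\end{lemma}

\bp (i) Let $i$ be complex, $e\in N_i$ and $f=\tau(e)^*$. Then
$$
x\cdot e=fxe=\big(f(xex^{-1})f^{-1}\big)\,x\,(x^{-1}fx).
$$
The root $w_x\alpha_i$ is negative and differs from $-\alpha_j$, and $-w_x^{-1}\alpha_j$ is positive and differs from~$\alpha_i$. So the outer factors lie in the unipotent radicals of the lower parabolic subgroup defined by $j$ and of the upper one defined by $i$. These are normalized by $n_j$ and $n_i$, whence $x\cdot en_i\in N^-(x\cdot n_i)N$. By \eqref{edress} we get $x\cdot D_i\subset\Sigma_{x\cdot n_i}$, which gives the first two claims. As $G_i=T_i\sqcup T_iD_i$, it also shows that the stabilizer of $x$ in $G_i$ lies in $T_i$. Thus $x\cdot g=x\cdot n_i$ forces $g\in T_in_i\cap D_i=\{n_i\}$.

Let $i$ be real and let $y$ be a pole. The open hemisphere around $y$ consists of elements $yg$, where $g\in G_i$ has positive upper left entry. Such $g$ lie in $N_i^*AN_i$, and $yN_i^*y^{-1}\subset N^-$, so this hemisphere is contained in $\Sigma_y$. The elements $g\in G_i$ with $x\cdot g=y$ form a nontrivial coset of $T_i$. This proves (i).

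(ii) The description of $[x]_i$ follows from (i). Now let $i$ be a descent of $y$. If $\theta_y\alpha_i=\alpha_i$, then $y$ is a pole. Otherwise $i$ is a complex ascent of $y\cdot n_i^{-1}$, since the involution defined by this point maps $\alpha_i$ to $-s_i\theta_y\alpha_i$.

(iii) By (ii) and \eqref{ewprime} it is enough to consider a point $x=x_0\cdot g$, $g\in G$, without descents. Then $\theta_x$ is in Satake position. By \eqref{ecartan} and the conjugacy statement above, $g\in KT$.
\ep

Finally, \eqref{edress} shows that for $C=\bar D_i$ or $C=G_i$
\begin{equation}\label{esat}
\Sigma_x\cdot C=M\cap(x\cdot C\,AN)\ \text{ is the union of the leaves that meet }\ x\cdot C.
\end{equation}

\section{Quantum symmetric spaces}\label{s2}

We follow the conventions of \cite[Section~2]{NT}. Thus $U_q\g$ is a Hopf $*$-algebra with
$$
\Dhat(E_i)=E_i\otimes1+K_i\otimes E_i,\quad\Dhat(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\quad E_i^*=F_iK_i,
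$$
and $U_q\bb$ is generated by the $E_i$ and $K_i^{\pm1}$. The irreducible modules are $V_\lambda$, $\lambda\in P_+$, with highest weight unit vectors $\xi_\lambda$. Their matrix coefficients span the Hopf $*$-algebra $(\C[G_q],\Delta)$, which has C$^*$-completion $C(G_q)$ and dual $\U(G_q)=\prod_\lambda B(V_\lambda)$. The universal R-matrix satisfies $\RR\Dhat(\cdot)=\Dhat^{op}(\cdot)\RR$, $\RR^*=\RR_{21}$ and, on weight vectors,
\begin{equation}\label{eR}
\RR(u\otimes v)\in q^{-(\wt u,\wt v)}u\otimes v+\sum_{\beta>0}U^+_\beta u\otimes U^-_{-\beta}v,
\end{equation}
where $U^+$ and $U^-$ are generated by the $E_i$ and by the $F_i$. Put $\RR^\tau=(\tau\otimes\iota)(\RR)=(\iota\otimes\tau)(\RR)$, and let $\check\RR$ be $\RR$ followed by the flip.

We identify the spaces $V_\lambda$ for different $q\in(0,1]$ by applying the Gram--Schmidt process to their canonical bases. The word \emph{analytic} will mean real-analytic in $q$ on $(0,1]$, endpoint included. The operators $E_i$, $F_i$ and $\RR$ have real analytic matrices. Since highest weight vectors form kernels of analytic matrices of constant rank, isotypic decompositions and the structure constants of $\C[G_q]$ are analytic as well. The basis vector $\xi_{w\lambda}$ of weight $w\lambda$ is a positive multiple of a monomial in the $F_i$ applied to $\xi_\lambda$. The embedding $V_{\lambda+\mu}\subset V_\lambda\otimes V_\mu$ maps $\xi_{w(\lambda+\mu)}$ to $\xi_{w\lambda}\otimes\xi_{w\mu}$. For $x\in X$ the classical action gives $x\xi_\lambda=\chi_x(\lambda)\xi_{w_x\lambda}$ for a character $\chi_x$ of $P$, and $x$ is determined by $w_x$ and $\chi_x$.

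Let $U\in\prod_\lambda B(V_\lambda)\otimes\C[G_q]$ be the unitary formed by the matrix coefficients, and let $U^\tau=(\tau\otimes\iota)(U)$. Given $\KK\in\U(G_q)$, put
$$
Z=(U^\tau)^*(\KK\otimes1)U,\qquad Z_{\zeta,\xi}=\big((\cdot\,\xi,\zeta)\otimes\iota\big)(Z),
$$
and let $\B_q\subset\C[G_q]$ be the linear span of the elements $Z_{\zeta,\xi}$. For $q=1$ and $\KK=x_0$ these are the functions $z\mapsto(z\xi,\zeta)$ on $M$, and $\B_1=\C[M]$ is the algebra of all $G$-finite functions on~$M$. Here and below we use that a $G$-invariant unital $*$-algebra of $G$-finite functions on a homogeneous space contains all such functions once it separates points.

By a \emph{quantization} of $M$ we mean an analytic family $\KK=\KK_q\in\U(G_q)$ with $\KK_1=x_0$ such that:
\enu{K1} $\Dhat(\KK)=\RR^{-1}(\KK\otimes1)\RR^\tau(1\otimes\KK)$ and $\KK^*=c\,\tau(\KK)$;
\enu{K2} $\KK\xi_\lambda$ is a positive multiple of $x_0\xi_\lambda$ for all $\lambda\in P_+$;
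\enu{K3} for every $\lambda$ and all $q$ close enough to $1$, the multiplicity of $V_\lambda$ in $\B_q$ does not exceed its multiplicity in $\C[M]$.

\smallskip

Every symmetric space has a standard quantization, for a suitable choice of $x_0$ and of $\theta$ within its $T$-conjugacy class. Let us say what is being quoted. Letzter~\cite{L1}, see also~\cite{Ko}, attaches to $\theta$ a coideal subalgebra $U^\theta_q\subset U_q\g$. As in~\cite{DCM} we take it to be a left coideal $*$-subalgebra with the standard parameters. It has analytic generators whose values at $q=1$ generate the enveloping algebra of the Lie algebra of $K$, and it satisfies the Iwasawa decomposition $U_q\g=U^\theta_q\,U_q\bb$. Extending a construction of Bao and Wang~\cite{BW}, Balagovi\'c and Kolb~\cite{BK} found an element $\KK$ with
\begin{equation}\label{eint}
\KK b=\tau(b)\KK\qquad(b\in U^\theta_q),
\end{equation}
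and De Commer and Matassa \cite[Section~4]{DCM} brought it into the form (K1). In their normalization $c=1$ and signs appear in the coproduct formula. One passes to ours by multiplying $\KK$ on $V_\lambda$ by a character of $\lambda$, which does not affect~$\B_q$.

The element $\KK$ is a product of Lusztig's braid operators, a diagonal operator whose eigenvalues are powers of $q$ times constants of modulus one, and the unitriangular quasi-K-matrix. The last factor fixes the vectors $\xi_\lambda$, which gives (K2). It intertwines the generators of $U^\theta_q$ with their bar conjugates, which have the same classical limits. Since $\xi_\lambda$ is cyclic for $U^\theta_q$, this factor is analytic and equals $1$ at $q=1$. Finally, \eqref{eint} implies that every $f\in\B_q$ satisfies
\begin{equation}\label{einv}
f(b\,\cdot)=\hat\eps(b)f\qquad(b\in U^\theta_q).
\end{equation}
The dimension of the space of $U^\theta_q$-invariant functionals on $V_\lambda$ is upper semicontinuous in $q$, so (K3) holds.

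From now on we fix any quantization of $M$ and write $B_q=C(K_q\backslash G_q)$ for the closure of $\B_q$ in $C(G_q)$. For the standard quantization $\B_q$ is the whole algebra of invariants, see Remark~\ref{rLetzter}. We have
\begin{equation}\label{ecoact}
(\iota\otimes\Delta)(Z)=(U^\tau_{13})^*Z_{12}U_{13},
\end{equation}
so $G_q$ acts on $B_q$ on the right. The action of $T$ defines a grading with $\deg Z_{\zeta,\xi}=\wt\xi-\tau\wt\zeta$.

\begin{lemma}\label{lrel}
The space $\B_q$ is a unital $*$-algebra, and
\begin{equation}\label{efusion}
(\Dhat\otimes\iota)(Z)=\RR_{12}^{-1}Z_{13}\RR^\tau_{12}Z_{23}=Z_{23}\RR^\tau_{21}Z_{13}\RR_{21}^{-1}.
\end{equation}
If $\zeta\in V_\lambda$ has weight $\nu$ and $b\in\B_q$ is homogeneous, then
\begin{equation}\label{ecomm}
Z_{\zeta,\xi_\lambda}\,b\in q^{-(\lambda+\tau\nu,\deg b)}\,b\,Z_{\zeta,\xi_\lambda}+\sum_{\wt\zeta'>\nu}\B_q\,Z_{\zeta',\xi_\lambda}.
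\end{equation}
\end{lemma}

\bp The first equality in \eqref{efusion} follows from (K1) and $\RR_{12}U_{13}U_{23}=U_{23}U_{13}\RR_{12}$. Since $Z^*=(c\otimes1)(\tau\otimes\iota)(Z)$, the space $\B_q$ is selfadjoint, and taking adjoints gives the second equality. By \eqref{eR}, an entry of $Z_{13}\RR^\tau_{12}Z_{23}$ is a power of $q$ times $Z_{\zeta,\xi}Z_{\zeta',\xi'}$, plus similar products in which $\xi$ is replaced by vectors of higher weight. By induction all products lie in $\B_q$.

For \eqref{ecomm} let $b=Z_{\eta,\xi}$, apply the last two expressions in \eqref{efusion} to $\xi\otimes\xi_\lambda$, and pair with $\eta\otimes\zeta$. In the right one both R-matrices act diagonally, and we get $q^{(\lambda,\deg b)}Z_{\zeta,\xi_\lambda}b$. In the left one the diagonal parts give $q^{-(\tau\nu,\deg b)}bZ_{\zeta,\xi_\lambda}$. The other parts lower the weight in the second leg, so they contribute terms with $\wt\zeta'>\nu$.
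\ep

Let $\OO$ be the ring of germs at $q=1$ of complex-valued analytic functions. It is a discrete valuation ring with uniformizer $h=-\log q$. Let $\BB$ be the $\OO$-span of the germs of the sections $q\mapsto Z_{\zeta,\xi}\in\C[G_q]$. By the preceding proof it is a $*$-algebra.

\begin{lemma}\label{lflat}
Evaluation at $q=1$ defines an isomorphism $\BB/h\BB\cong\C[M]$.
\end{lemma}

\bp The map is surjective and respects the isotypic decompositions. Each isotypic component of $\BB$ is a submodule of a free $\OO$-module of finite rank, hence is free. By (K3) its rank is at most the dimension of the corresponding component of $\C[M]$.
\ep

\section{Irreducible representations}\label{s3}

In this section $q<1$ unless a whole family is being considered. Write $u=\left(\begin{smallmatrix}\alpha&-q\gamma^*\\ \gamma&\alpha^*\end{smallmatrix}\right)$ for the fundamental corepresentation of $SU_q(2)$. The formulas
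$$
\varrho_q(\alpha)e_n=\sqrt{1-q^{2n}}\,e_{n-1},\qquad\varrho_q(\gamma)e_n=-q^ne_n
$$
define a representation of $C(SU_q(2))$ on $\ell^2=\ell^2(\Z_+)$, whose image is the Toeplitz algebra~$\TT$. Let $\sigma_i\colon C(G_q)\to C(SU_{q_i}(2))$, $q_i=q^{(\alpha_i,\alpha_i)/2}$, be the restriction map, and put $\pi_i=\varrho_{q_i}\sigma_i$. Every $t\in T$ defines a character $\pi_t$ of $C(G_q)$, and composing $\pi_i$ with the characters of $\TT$ gives the $\pi_t$ with $t\in T_i$. By~\cite{So}, see also \cite[Lemma~3.4]{NT}, every irreducible representation of $C(G_q)$ is equivalent to some $\pi_t\otimes\pi_{i_1}\otimes\dots\otimes\pi_{i_n}$. The algebra $C(G_q)$ is of type~I, and hence so is $B_q$. Using \eqref{ecoact} we can tensor representations of $B_q$ on the right by representations of $C(G_q)$.

Let $\pi$ be a representation of $B_q$ on $H$. We write $\pi(Z)$ for $(\iota\otimes\pi)(Z)$. A unit vector $\Omega\in H$ is a \emph{vacuum vector of shape} $x\in X$ if there are numbers $r_\lambda>0$ with
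$$
\pi(Z)(\xi_\lambda\otimes\Omega)=r_\lambda\,x\xi_\lambda\otimes\Omega\qquad(\lambda\in P_+).
$$

\begin{theorem}\label{treps}
For every $x\in X$ there is a unique, up to equivalence, irreducible representation $\pi_x$ of $B_q$ with a vacuum vector of shape $x$. The representations $\pi_x$ are pairwise inequivalent, and every irreducible representation of $B_q$ is equivalent to one of them. For $t\in T$ and for every ascent $i$ of $x$,
\begin{equation}\label{etensor}
\pi_x\otimes\pi_t\cong\pi_{x\cdot t},\qquad\pi_x\otimes\pi_i\cong\bigoplus_{y\in x*i}\pi_y.
\end{equation}
\end{theorem}

We begin with general properties of vacuum vectors. For $w\in W$ put
$$
H^w=\{\eta\in H\mid\pi(Z)(\xi_\lambda\otimes\eta)\in\xi_{w\lambda}\otimes H\ \text{ for all }\lambda\in P_+\}.
$$
We call $\pi$ \emph{standard of shape} $x$ if it has a cyclic vacuum vector $\Omega$ of shape $x$ and $H^{w_x}=\C\Omega$.

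\begin{lemma}\label{lvac}
Let $\pi$ have a cyclic vacuum vector $\Omega$ of shape $x$. Put $w=w_x$ and $a_\lambda=\pi(Z_{x\xi_\lambda,\xi_\lambda})$. Then:
\enu{i} $\pi(Z_{\zeta,\xi_\lambda})=0$ if $\wt\zeta\not\le w\lambda$; the operators $a_\lambda$ are positive, injective and commute, and
\begin{equation}\label{eqcomm}
a_\lambda\pi(b)=q^{-(\lambda+\theta_x\lambda,\deg b)}\pi(b)a_\lambda
\end{equation}
for homogeneous $b\in\B_q$; in particular, $\pi$ determines $x$;
\enu{ii} if $\pi$ is standard, then it is irreducible, $\|a_\lambda\|=r_\lambda$ for all $\lambda$, and the eigenvalue $r_\rho$ of $a_\rho$ is simple.
\end{lemma}

\bp (i) If $\wt\zeta\not\le w\lambda$, then by \eqref{ecomm} the operator $\pi(Z_{\zeta,\xi_\lambda})$ kills $\pi(\B_q)\Omega$. A second application of \eqref{ecomm} gives \eqref{eqcomm}. The degree $\mu-\theta_x\mu$ of $a_\mu$ is orthogonal to $\lambda+\theta_x\lambda$, so $a_\lambda$ commutes with $a_\mu$ and $a_\mu^*$. By \eqref{eqcomm} the vectors $\pi(b)\Omega$ form a total set of eigenvectors of the normal operator $a_\lambda$, with positive eigenvalues. These lie in $r_\lambda q^{\delta\Z}$, where $\delta>0$ is such that $(P,P)\subset\delta\Z$.

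(ii) The commutant of $\pi$ preserves $H^w=\C\Omega$, so it is trivial. Let $\zeta\in V_\mu$ have weight $w(\mu-\beta)$ with $\beta>0$, and suppose $b=\pi(Z_{\zeta,\xi_\mu})\ne0$. By (i) we have $w\beta>0$, hence $\theta_x\beta>0$. By \eqref{eqcomm}, $b$ multiplies the eigenvalues of $a_\lambda$ by $q^{-(\lambda,\beta+\theta_x\beta)}$. This factor is at least $1$, and it exceeds $1$ for $\lambda=\rho$. Take the top eigenspace of $a_\lambda$, and inside it the top eigenspace of $a_\rho$. It is killed by all such $b$, so it equals $\C\Omega$.
\ep

\begin{lemma}\label{lpure}
Let $\pi$ be any representation, $x\in X$ and $w=w_x$. Assume that $\pi(Z)(\xi_\mu\otimes\eta)=\xi_{w\mu}\otimes\eta'$ for some $\mu\in P_+$ and $\eta,\eta'\in H$. Let $v\in V_\lambda$ be either $\xi_\lambda$, or $\xi_{s_i\lambda}$ with $\lambda=\omega_i$ and $i$ an ascent of $x$. Then
\begin{equation}\label{epure}
\check\RR\,\pi(Z)\big((v\otimes\xi_\mu)\otimes\eta\big)=q^{-(\wt v,\theta_x\mu)}\,\xi_{w\mu}\otimes\pi(Z)(v\otimes\eta').
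\end{equation}
If $\mu=\rho-\omega_i$, then only the weights $w(\lambda-n\alpha_i)$, $n\ge0$, occur in $\pi(Z)(v\otimes\eta')$.
\end{lemma}

\bp The operator $\RR^\tau$ acts diagonally on $v\otimes\xi_{w\mu}$. This is clear for $v=\xi_\lambda$. In the other case the only possible further term is a multiple of $E_iv\otimes F_{\tau(i)}\xi_{w\mu}$, and it vanishes because $(w\mu,\alpha_{\tau(i)})=(\mu,\theta_x\alpha_i)\le0$. So \eqref{epure} follows from \eqref{efusion}.

If $\mu=\rho-\omega_i$, then $v\otimes\xi_\mu\in V_{\lambda+\mu}$. Hence every weight that occurs in $\pi(Z)(v\otimes\eta')$ is the weight of a vector $v'\ne0$ with $\xi_{w\mu}\otimes v'\in V_{\mu+\lambda}$. On this submodule $\RR=q^{-2(\lambda,\mu)}\RR_{21}^{-1}$. Comparing the diagonal terms we get $(w\mu,\wt v')=(\mu,\lambda)$. Thus $\wt v'=w(\lambda-\beta)$ with $\beta\ge0$ and $(\beta,\mu)=0$, that is, $\beta\in\Z_+\alpha_i$.
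\ep

By \eqref{epure} with $v=\xi_\lambda$, the definition of a vacuum vector need only be checked for fundamental weights.

We now let $q$ vary. A \emph{vacuum family of shape} $x$ is a family of states $\varphi^q$ on $B_q$, $q\in(0,1]$, such that the functions $q\mapsto\varphi^q(Z_{\zeta,\xi})$ are analytic, $\varphi^1$ is the evaluation at $x$, and for $q<1$ the state $\varphi^q$ is defined by the vacuum vector of a standard representation of shape~$x$.

\begin{lemma}\label{lunique}
There is at most one vacuum family of a given shape.
\end{lemma}

\bp Suppose $\varphi$ and $\psi$ are different vacuum families of shape $x$. By analyticity $\varphi-\psi$ is a nonzero $\OO$-linear map $\BB\to\OO$. Write its image as $h^n\OO$. By Lemma~\ref{lflat}, the reduction of $h^{-n}(\varphi-\psi)$ modulo $h$ is a nonzero hermitian functional $D$ on $\C[M]$, and $D(1)=0$.

Vacuum vectors are eigenvectors of every $f=Z_{\zeta,\xi_\lambda}$. Therefore
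$$
(\varphi-\psi)(bf)=(\varphi-\psi)(b)\,\varphi(f)+\psi(b)\,(\varphi-\psi)(f)\qquad(b\in\BB),
$$
and so $D(bf)=D(b)f(x)+b(x)D(f)$ for $b\in\C[M]$. The same holds for $\bar f$. The functions $f$ and $\bar f$ generate $\C[G]$, hence $\C[M]$, so $D$ is a real point derivation at $x$. It is thus given by a tangent vector $xY$, with $Y$ in the Lie algebra of $G$. Since $\varphi$ and $\psi$ have the same shape, $xY\xi_\lambda\in\R\,x\xi_\lambda$. As $Y$ is skew-adjoint, $Y\xi_\lambda=0$ for all $\lambda$. So $D$ kills all the generators, a contradiction.
\ep

\begin{lemma}\label{lmult}
Let $\varphi$ be a vacuum family of shape $x$, and assume $\theta_x\alpha_i=\pm\alpha_i$. Consider the $SU_{q_i}(2)$-equivariant maps
$$
\Phi=(\varphi^q\otimes\sigma_i)\Delta\colon\B_q\to\C[SU_{q_i}(2)],\qquad q\in(0,1].
$$
If $i$ is compact for $x$, then $\Phi(\B_q)=\C1$. Otherwise $\Phi(\B_q)$ contains only integer spins, each at most once.
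\end{lemma}

\bp Let $\NN\subset\BB$ be spanned by the elements $Z_{\zeta,\xi_\mu}-\varphi(Z_{\zeta,\xi_\mu})1$ with $(\mu,\alpha_i)=0$. For such $\mu$ the vectors $\xi_\mu$ and $x\xi_\mu$ are fixed by the copies of $SU_{q_i}(2)$ defined by $i$ and $\tau(i)$, respectively. So $\NN$ is $SU_{q_i}(2)$-invariant by \eqref{ecoact}. Since $\varphi$ vanishes on $\BB\NN+\NN^*\BB$, so does $\Phi$. By Lemma~\ref{lflat}, $\Phi(\BB)/h\Phi(\BB)$ is therefore an $SU(2)$-equivariant quotient of $\C[M]/I$, where $I$ is the ideal generated by the classical limits of $\NN$ and $\NN^*$.

The functions $z\mapsto(z\xi_\mu,\zeta)$ with $(\mu,\alpha_i)=0$ and their conjugates generate $\C[G/G_i]$. As the complexified quotient map $G\to G/G_i$ is smooth, the maximal ideal of $xG_i$ in $\C[G/G_i]$ generates the ideal of the coset $xG_i$ in $\C[G]$. For $z=xg$ the relation $\tau(z)z=c^{-1}$ reads $\theta_x(g)=g^{-1}$. Hence $\C[M]/I$ is a quotient of the algebra $R$ obtained by imposing this relation in $\C[SU(2)]$.

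If $i$ is compact, the relation says that $g$ is scalar, so $R=\C^2$ with the trivial action. If $\theta_x=\Ad J$ on $G_i$, it says that $Jg$ is traceless, so $R=\C[S^2]$. This bounds the ranks of the isotypic components of $\Phi(\BB)$, which are free $\OO$-modules of finite rank. These ranks bound the dimensions at every $q$, since a minor of an analytic matrix that vanishes near $1$ vanishes identically.
\ep

The next lemma collects what we need about the Podle\'s spheres \cite{P,Koo}.

\begin{lemma}\label{lPodles}
Let $k=\left(\begin{smallmatrix}0&\bar p\\ p&d\end{smallmatrix}\right)$, with $p\ne0$ and $d\in\R$, have eigenvalues $\kappa_-<0<\kappa_+$. Let $C\subset\C[SU_q(2)]$ be the unital algebra generated by the entries of $m=u^*ku$, and put $\sa=m_{11}$, $\sbb=m_{21}$.
\enu{i} For $q\in(0,1]$ the algebra $C$ contains each integer spin once, and the monomials $\sa^l\sbb^s$ and $\sbb^{*s}\sa^l$ with $l+s\le n$ form a basis of the sum of the components of spin at most $n$.
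\enu{ii} For $q<1$ we have $\ell^2=\ell_+\oplus\ell_-$, where $\ell_\pm$ is generated under $\varrho_q(C)$ by a unit vector $\eta_\pm$ with $\sa\eta_\pm=\kappa_\pm\eta_\pm$, and $\ker\sbb=\C\eta_+\oplus\C\eta_-$. The restriction of the counit to $C$ is a limit of vector states from $\ell_+$, and also from $\ell_-$.
\end{lemma}

\bp The relations in $\C[SU_q(2)]$ give $m_{22}=d-q^2\sa$. Then $m^2=dm+|p|^2$ becomes
$$
\sbb\sa=q^2\sa\sbb,\quad\sbb^*\sbb=(\kappa_+-\sa)(\sa-\kappa_-),\quad\sbb\sbb^*=(\kappa_+-q^2\sa)(q^2\sa-\kappa_-).
$$
So the monomials of degree at most $n$ span the space of all polynomials of degree at most $n$ in the entries of $m$. This space contains the highest weight vectors $1,\sbb,\dots,\sbb^n$, so its dimension is at least $(n+1)^2$, which is the number of the monomials. This proves (i).

On $\ell^2$ we have $\gamma=\gamma^*$, and $\sa=\bar p\alpha^*\gamma+p\gamma\alpha+d\gamma^2$ is a compact Jacobi matrix. The upper left entry of $ku=um$ reads
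$$
\bar p\gamma=\alpha\sa-q\gamma\sbb.
$$
The kernel of $\sa$ is $\sbb$-invariant and at most one-dimensional. If $\eta$ lies in it, then $\sbb\eta=p'\eta$ with $|p'|=|p|$, and $(\bar p+qp')\gamma\eta=0$ gives $\eta=0$. Thus $\sa$ is injective. In any nonzero invariant subspace, an eigenvector of $\sa$ with eigenvalue of maximal modulus is killed by $\sbb$. So $\ker\sbb$ generates $\ell^2$.

Now $\ker\sbb$ is the sum of the eigenspaces of $\sa$ for $\kappa_\pm$. A vector $\eta$ belongs to the one for $\kappa_\pm$ exactly when $(\alpha\eta,\gamma\eta)$ is a $\kappa_\pm$-eigenvector of $k\otimes1$, that is, when $\kappa_\pm\alpha\eta=\bar p\gamma\eta$. This recursion has a one-dimensional space of solutions, and they are square summable. On $\ell_\pm$ the eigenvalues of $\sa$ are $q^{2n}\kappa_\pm$, and $\sbb^*$ is a weighted shift with weights tending to $|p|$. The counit maps $\sa$ to $0$ and $\sbb$ to $p$, so the last claim follows.
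\ep

We come to the main step.

\begin{proposition}\label{pascent}
Let $\varphi$ be a vacuum family of shape $x$, and let $i$ be an ascent of $x$. Then for every $y\in x*i$ there is a vacuum family of shape $y$. For $q<1$ the associated representations satisfy $\pi_x\otimes\pi_i\cong\bigoplus_{y\in x*i}\pi_y$, and $\pi_x$ is weakly contained in each $\pi_y$.
\end{proposition}

\bp Let $\pi=\pi_x$ act on $H$ with vacuum vector $\Omega$. Put
$$
w=w_x,\quad j=\tau(i),\quad\omega=\omega_i,\quad\mu=\rho-\omega,\quad v=\xi_{s_i\omega},
$$
and let $w'$ be the element \eqref{ewprime}.

\smallskip\noindent\emph{Step 1.} We claim that $\pi(Z)(\xi\otimes\Omega)=k\xi\otimes\Omega$ for $\xi\in\C\xi_\omega+\C v$, where
\begin{equation}\label{ek}
k\xi_\omega=k_{21}\xi_{w\omega},\qquad kv=k_{12}\xi_{ws_i\omega}+k_{22}\xi_{w\omega},
\end{equation}
the coefficients $k_{21}$ and $k_{12}$ are nonzero with phases independent of $q\in(0,1]$, and $k_{22}=0$ if $i$ is complex.

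The statement about $k_{21}$ holds by definition. By Lemma~\ref{lpure} we have $\pi(Z)(v\otimes\Omega)=\xi_{ws_i\omega}\otimes\eta_1+\xi_{w\omega}\otimes\eta_2$. By \eqref{eqcomm},
$$
a_\lambda\eta_1=r_\lambda\eta_1,\qquad a_\lambda\eta_2=q^{(\lambda,\alpha_i+\theta_x\alpha_i)}r_\lambda\eta_2.
$$
Lemma~\ref{lvac}(ii) shows that $\eta_1\in\C\Omega$, and that $\eta_2\in\C\Omega$ if $i$ is real. If $i$ is complex, the exponent is negative for $\lambda=\mu$, and $\|a_\mu\|=r_\mu$ forces $\eta_2=0$.

To find the phase of $k_{12}$, apply \eqref{epure} to $v\otimes\xi_\omega\otimes\Omega$. The module $V_{2\omega-\alpha_i}$ occurs once in $V_\omega\otimes V_\omega$, and $\check\RR$ acts on it by a nonzero real scalar. The component of $v\otimes\xi_\omega$ in it is a nonzero real highest weight vector. Pairing both sides of \eqref{epure} with a real extremal vector of weight $w(2\omega-\alpha_i)$ in this submodule, we see that $k_{12}$ is a nonzero real multiple of $\chi_x(\omega-\alpha_i)$. At $q=1$ the map $k$ is the restriction of $x$, so $k_{12}\ne0$ there too. By continuity the phase is constant.

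\smallskip\noindent\emph{Step 2.} Put $\Pi=\pi\otimes\pi_i$. By \eqref{ecoact},
\begin{equation}\label{ePi}
\Pi(Z)=U_j^*\,\pi(Z)\,U_i,
\end{equation}
where $U_l=(\iota\otimes\pi_l)(U)$ acts in the first and third legs. The subspace $\Omega\otimes\ell^2$ is cyclic for~$\Pi$, because $\Delta(\B_q)(1\otimes\C[G_q])=\B_q\otimes\C[G_q]$. We claim that it contains $(H\otimes\ell^2)^{w'}$.

Let $\tilde\eta\in(H\otimes\ell^2)^{w'}$, and let $\eta\in H$ be one of its coordinates. The unitary $U_i$ fixes $\xi_\mu\otimes\tilde\eta$. The vector $\xi_{w'\mu}$ is a highest weight vector for the $j$th copy of $SU_{q_i}(2)$, and the module it generates has lowest weight $s_jw'\mu=w\mu$. So by \eqref{ePi} only weights $\ge w\mu$ occur in $\pi(Z)(\xi_\mu\otimes\eta)$. By Lemma~\ref{lvac}(i) this vector equals $x\xi_\mu\otimes a_\mu\eta$. Since $w\alpha_i<0$, Lemma~\ref{lpure} now shows that for every $\lambda$ only weights $\ge w\lambda$ occur in $\pi(Z)(\xi_\lambda\otimes a_\mu\eta)$. Hence $a_\mu\eta\in H^w=\C\Omega$, and $\eta\in\C\Omega$ since $a_\mu$ is injective.

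\smallskip\noindent\emph{Step 3.} Let $i$ be complex. We have $\alpha e_0=0$ and $\gamma e_0=-e_0$. Thus $U_l(\xi\otimes e_0)=n_l\xi\otimes e_0$ for every extremal vector $\xi$ killed by $E_l$. For every fundamental weight $\lambda$ the vector $\pi(Z)(n_i\xi_\lambda\otimes\Omega)$ is a positive multiple of $xn_i\xi_\lambda\otimes\Omega$. For $\lambda=\omega$ this is Step~1, and otherwise $n_i\xi_\lambda=\xi_\lambda$. As $E_j$ kills $n_j^{-1}xn_i\xi_\lambda$, formula \eqref{ePi} shows that $\Omega\otimes e_0$ is a vacuum vector of shape $x\cdot n_i$.

The weights $w\omega$ and $ws_i\omega$ lie on different $\alpha_j$-strings, and $w'\omega$ is the top of the second string. By \eqref{ek} and \eqref{ePi} this has two consequences. First, the part of $\Pi(Z)(\xi_\omega\otimes\Omega\otimes\eta)$ on the first string has norm $|k_{21}|\,\|\alpha\eta\|$. With Step~2 this gives $(H\otimes\ell^2)^{w'}=\C(\Omega\otimes e_0)$. Second, $\Pi(Z_{\xi_{w'\omega},v})$ acts on $\Omega\otimes\ell^2$ as $k_{12}\gamma^{*n}\alpha^*$ for some $n\ge0$, so $\Omega\otimes e_0$ is cyclic. Hence $\Pi$ is standard.

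Its vacuum state is $(\varphi^q\otimes\psi^q\sigma_i)\Delta$, where $\psi^q$ is the vector state given by $e_0$. The values of $\psi^q$ on the basis monomials $\alpha^{*l}\gamma^m\gamma^{*n}$ and $\gamma^m\gamma^{*n}\alpha^l$ do not depend on $q$. So $\psi^q$ is analytic, and $\psi^1$ is the evaluation at $n_i$. We have obtained a vacuum family of shape $x\cdot n_i$. The weak containment holds because the counit factors through $\pi_i$.

\smallskip\noindent\emph{Step 4.} Let $i$ be real. Then $(\xi_\omega,v)$ and $(\xi_{w'\omega},\xi_{w\omega})$ are the standard bases of fundamental modules for the $i$th and $j$th copies of $SU_{q_i}(2)$. In these bases $k$ is a $2\times2$ matrix with $k_{11}=0$. Let $\Phi$ be as in Lemma~\ref{lmult}. It maps the corresponding $2\times2$ block of $Z$ to $u^*ku$. The entries of this block have $\Omega$ as an eigenvector and generate an $SU_{q_i}(2)$-invariant algebra, so $\Phi$ is multiplicative on that algebra.

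The selfadjoint space $\Phi(\B_q)$ contains $1$ and the entries of $u^*ku$ and $u^*k^*u$, and it contains spin $1$ at most once. Hence $k^*$ is a linear combination of $k$ and $1$, and since $k_{11}=0$, it is a multiple of $k$. By Step~1 there is then a constant $\epsilon\in\T$, independent of $q$, such that $\bar\epsilon k$ is selfadjoint. Apply Lemma~\ref{lPodles} to $\bar\epsilon k$, with $q_i$ in place of $q$. Then $C\subset\Phi(\B_q)$, and equality holds by Lemma~\ref{lmult}.

For $q=1$ and $g\in G_i$ the restriction of $x\cdot g$ to $\C\xi_\omega+\C v$ is $g^{-1}kg$. So the poles $y_\pm$ satisfy $y_\pm\xi_\omega=\pm\epsilon\,\xi_{w'\omega}$, while $y_\pm\xi_{\omega_l}=x\xi_{\omega_l}$ for $l\ne i$. For such $l$ the unitaries $U_i$ and $U_j$ act trivially on $\xi_{\omega_l}$ and $x\xi_{\omega_l}$. The $2\times2$ block of $\Pi(Z)$ acts on $\Omega\otimes\ell^2$ as $\epsilon m$. It follows from Lemma~\ref{lPodles}(ii) and Step~2 that $\Omega\otimes\eta_\pm$ are vacuum vectors of shapes $y_\pm$, that together they generate $\Pi$, and that they span $(H\otimes\ell^2)^{w'}$. By Lemma~\ref{lvac}(i), $\bar\epsilon\,\Pi(Z_{\xi_{w'\omega},\xi_\omega})$ is positive and injective on the subrepresentation generated by the first vector, and negative on the one generated by the second. So $\Pi$ is the direct sum of two standard representations of shapes $y_\pm$.

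Their vacuum states are $\psi_\pm\Phi$, where $\psi_\pm$ is the functional on $C$ that maps $\sa^l$ to $\kappa_\pm^l$ and kills the other basis monomials. The eigenvalues $\kappa_\pm$ are analytic, and the monomials are analytic and linearly independent for every $q\in(0,1]$. So the states are analytic. At $q=1$ they are the evaluations at $y_\pm$. Finally, $\varphi^q$ is the composition of $\Phi$ with the counit, so the weak containment follows from Lemma~\ref{lPodles}(ii).
\ep

By (K2), the characters $\pi_t$ restrict to vacuum families of shapes $x_0\cdot t$. Lemma~\ref{lrankone}(iii), Proposition~\ref{pascent} and Lemma~\ref{lunique} therefore show that \emph{there is exactly one vacuum family of every shape} $x\in X$. We define $\pi_x$ to be the associated standard representation, and write $H_x$ for its space. Translation by $t\in T$ turns a vacuum family of shape $x$ into one of shape $x\cdot t$, so \eqref{etensor} holds.

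\begin{lemma}\label{lorbit}
Let $\varrho$ be a representation of $C(SU_{q_i}(2))$ on a separable space, and let $x\in X$. Then $\pi_x\otimes\varrho\sigma_i$ is contained in a direct integral of representations $\pi_z$, $z\in[x]_i$. Every irreducible subrepresentation of it is equivalent to one of these $\pi_z$.
\end{lemma}

\bp Let $i$ be an ascent. The representation $\varrho\sigma_i$ is a direct integral of representations $\pi_t$ and $\pi_t\otimes\pi_i$ with $t\in T_i$, and we apply \eqref{etensor}. If $i$ is a descent, then $\pi_x\subset\pi_y\otimes\pi_i$ for some $y\in[x]_i$ with ascent $i$, and we apply the first case to $y$ and $\varrho_{q_i}\otimes\varrho$. If $i$ is compact, then by Lemma~\ref{lmult} every unit vector $\Omega\otimes\eta$ defines the vacuum state of $\pi_x$. Such vectors generate the representation, as in Step~2 above, so it is a multiple of $\pi_x$.

The last claim holds because a pure state of a separable C$^*$-algebra that is an integral of positive functionals is proportional to almost all of the nonzero ones.
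\ep

\bp[Proof of Theorem~\ref{treps}] By Lemma~\ref{lvac} the representations $\pi_x$ are irreducible and inequivalent, and uniqueness will follow once we know that there are no others.

Let $\pi$ be a representation of $B_q$. Then $(\pi\otimes\pi_i)(B_q)\subset\pi(B_q)\otimes\TT$. Extending pure states to the larger algebra we obtain the following fact.

\smallskip\noindent
$(*)$ \emph{Every irreducible representation weakly contained in $\pi\otimes\pi_i$ is contained in $\pi'\otimes\pi_i$ or in $\pi'\otimes\pi_t$, $t\in T_i$, for some irreducible $\pi'$ weakly contained in $\pi$.}

\smallskip\noindent
By $(*)$, Lemma~\ref{lorbit} and induction on $n$, every irreducible representation of $B_q$ weakly contained in $\pi_t\otimes\pi_{i_1}\otimes\dots\otimes\pi_{i_n}$ is one of the $\pi_x$. Since pure states of $B_q$ extend to pure states of $C(G_q)$, this accounts for all irreducible representations.
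\ep

\begin{remark}\label{rLetzter}
For the standard quantization, $\B_q$ coincides with the algebra $\tilde\B_q$ of all $f\in\C[G_q]$ that satisfy \eqref{einv} both for $b\in U_q^\theta$ and for $b\in T\cap K$. A comparison of this kind is made in~\cite{DCM} apart from some exceptional pairs. Here is an argument that covers all cases.

The inclusion $\B_q\subset\tilde\B_q$ holds because $\tau(t)^{-1}\KK t=\KK$ for $t\in T\cap K$, by Lemma~\ref{lunique}. By the Iwasawa decomposition an element of $\tilde\B_q$ is determined by its restriction to $U_q\bb$. So the highest weight vectors of $\tilde\B_q$ are the multiples of those elements $f_\mu$ that restrict to the character $\mu$ of $U_q\bb$. Such a $\mu$ is trivial on $T\cap K$, hence $\mu=(1-\theta)(\lambda-\nu)$ with $\lambda,\nu\in P_+$. By (K2), $Z_{x_0\xi_\lambda,\xi_\lambda}$ is a nonzero multiple of $f_{\lambda-\theta\lambda}$. Thus $f_{\nu-\theta\nu}$ and $f_{\nu-\theta\nu}f_\mu=f_{\lambda-\theta\lambda}$ lie in $\B_q$. The orthogonal complement of $\B_q$ in $\C[G_q]$ with respect to the Haar state is a left $\B_q$-module, and $\C[G_q]$ has no zero divisors. Therefore $f_\mu\in\B_q$.
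\end{remark}

\section{Composition series}\label{s4}

List the distinct elements $w_x$, $x\in X$, as $w_1,\dots,w_m$ in such a way that $w_l\rho\le w_k\rho$ implies $l\ge k$. Let $X_k=\{x\in X\mid w_x=w_k\}$. As a subset of $G$ this is a finite union of tori. Let $J_k^q\subset B_q$ be the closed ideal generated by the elements $Z_{\xi_{w_l\rho},\xi_\rho}$ with $l\le k$.

\begin{theorem}\label{tcomp}
For $q\in(0,1)$ we have $0=J^q_0\subset J^q_1\subset\dots\subset J^q_m=B_q$ and
$$
J^q_k/J^q_{k-1}\cong\bigoplus_{x\in X_k/T}C(x\cdot T)\otimes\mathbb K(H_x),
$$
where $\mathbb K(H_x)$ is the algebra of compact operators on $H_x$.
\end{theorem}

For use in Section~\ref{s6} we carry out the proof for all $q$ simultaneously. Fix $a\in(0,1)$. The algebras $C(G_q)$, $q\in[a,1]$, form a continuous field in which the matrix coefficients are continuous sections \cite[Section~5]{NT}. The sections $Z_{\zeta,\xi}$ generate a continuous subfield with fibers $B_q$, where $B_1=C(M)$. Let $\Gamma$ be its C$^*$-algebra of continuous sections, and define ideals $J_k\subset\Gamma$ by the same generators as above. The irreducible representations of $\Gamma$ are the $\pi_x$ at parameters $q<1$ and the points of $M$. We say that $\pi_x$, and every point of $\Sigma_x$, has shape~$x$. Write $T_x$ for the stabilizer of $x$ in $T$.

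\begin{lemma}\label{lind}
We have $J_m=\Gamma$ and $J_k/J_{k-1}\cong\bigoplus_{x\in X_k/T}\operatorname{Ind}_{T_x}^T\Gamma_x$ as $C[a,1]$-algebras. Here $\Gamma_x$ is the quotient of $J_k/J_{k-1}$ whose spectrum consists of the representations of shape $x$. Its fibers are $\mathbb K(H_x)$ for $q<1$ and $C_0(\Sigma_x)$ for $q=1$.
\end{lemma}

\bp In a representation of shape $x$, the element $Z_{\zeta,\xi_\lambda}$ vanishes unless $\wt\zeta\le w_x\lambda$, and $Z_{\xi_{w_x\lambda},\xi_\lambda}$ is $\chi_x(\lambda)$ times a positive injective operator. For $q<1$ this is Lemma~\ref{lvac}, and for $q=1$ it follows from $\Sigma_x\subset N^-xAN$. So $J_m=\Gamma$, and the spectrum of $J_k/J_{k-1}$ consists of the representations with shapes in $X_k$.

The elements $Z_{\xi_{w_k\lambda},\xi_\lambda}$ define normal multipliers of $J_k/J_{k-1}$. The set of representations in which the spectrum of a normal multiplier lies in a given closed cone is closed. Hence the shape is a continuous $T$-equivariant map from the spectrum of $J_k/J_{k-1}$ to $X_k$, and the decomposition into induced algebras follows from~\cite{E}. For $q<1$ the fiber of $\Gamma_x$ is of type~I and has only one irreducible representation, so it is $\mathbb K(H_x)$.
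\ep

\bp[Proof of Theorem~\ref{tcomp}] Pass to the fiber at $q$ in Lemma~\ref{lind}. The group $T_x$ preserves the vacuum state of $\pi_x$, so it acts on $\mathbb K(H_x)$ through a unitary representation. Since characters of $T_x$ extend to $T$, this representation extends to $T$. Therefore $\operatorname{Ind}_{T_x}^T\mathbb K(H_x)\cong C(T/T_x)\otimes\mathbb K(H_x)$.
\ep

\section{Topology on the spectrum}\label{s5}

We have identified $X$ with the spectrum of $B_q$ for $q<1$, and with the set of leaves of $M$. In this section we give $X$ the Jacobson topology if $q<1$, and the quotient topology from $M$ if $q=1$. The closure of a point $y$ is denoted by $\bar y$.

\begin{theorem}\label{ttop}
The topology on $X$ does not depend on $q\in(0,1]$. Thus for $q<1$ the map $\Sigma_x\mapsto\pi_x$ is a $T$-equivariant homeomorphism of the leaf space of $K\backslash G$ onto the spectrum of $C(K_q\backslash G_q)$. The closure of $y\cdot S$, for $S\subset T$, is $\bar y\cdot\bar S$. Closures of points are determined by the following rules:
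\enu{i} if $i$ is an ascent of $x$ but not of $y$, then $x\in\bar y$ if and only if $x*i\subset\overline{[y]_i}$;
\enu{ii} if $i$ is a complex ascent of $x$ and an ascent of $y$, then $x\in\bar y$ if and only if $x*i\subset\overline{y*i}$;
\enu{iii} if neither rule applies for any $i$, then $x\in\bar y$ if and only if $x=y$.
\end{theorem}

Put $\langle z\rangle_i=(z\cdot T_i)\cup(z*i)$ if $i$ is an ascent of $z$, and $\langle z\rangle_i=[z]_i$ otherwise.

\begin{lemma}\label{lclos}
For every $q\in(0,1]$ we have:
\enu{a} if $x\in\bar y$, then $w_x\lambda\le w_y\lambda$ for all $\lambda\in P_+$, and $w_x=w_y$ only if $x=y$;
\enu{b} if $i$ is an ascent of $x$ and $z\in x*i$, then $x\in\bar z$;
\enu{c} $\overline{[y]_i}=\bigcup_{z\in\bar y}[z]_i$;
\enu{d} if $i$ is an ascent of $y$, then $\overline{y*i}$ is contained in $\bigcup_{z\in\bar y}\langle z\rangle_i$, and it contains $\langle z\rangle_i$ for every $z\in\bar y$ with ascent $i$.
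\end{lemma}

\bp Part (a) follows from the first sentence of the proof of Lemma~\ref{lind}, since vanishing and positivity pass to closures.

Let $q=1$. The closure of a union of leaves is invariant under Hamiltonian flows, so it is a union of leaves. Part (b) is contained in Lemma~\ref{lrankone}(i). By that lemma and \eqref{esat}, $\Sigma_z\cdot G_i$ is the union of the leaves indexed by $[z]_i$. If $i$ is an ascent of $z$, then $\Sigma_z\cdot\bar D_i$ is the union of the leaves indexed by $\langle z\rangle_i$, and those indexed by $z*i$ are dense in it. Now (c) and (d) follow from the equality $\overline{\Sigma_y\cdot C}=\overline{\Sigma_y}\cdot C$ for compact $C\subset G$.

Let $q<1$. Part (b) is contained in Proposition~\ref{pascent}. The set $\overline{y*i}$ is the support of $\pi_y\otimes\pi_i$, so the first half of (d) follows from $(*)$, \eqref{etensor} and Lemma~\ref{lorbit}. The second half holds because $\pi_y\otimes\pi_i$ weakly contains $\pi_z\otimes\pi_i$ and $\pi_z\otimes\pi_t$ for $z\in\bar y$ and $t\in T_i$.

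For (c), let $F$ be the support of $\pi_y\otimes\varrho\sigma_i$, where $\varrho$ is faithful. By Lemma~\ref{lorbit} we have $F\subset\overline{[y]_i}$. Extending pure states to $\pi_y(B_q)\otimes C(SU_{q_i}(2))$ and using the same lemma, we also get $F\subset\bigcup_{z\in\bar y}[z]_i$. On the other hand, $F$ is closed and contains $y$. The kernel of $\pi_y\otimes\varrho\sigma_i$ is $SU_{q_i}(2)$-invariant, so together with $z$ the set $F$ contains the supports of $\pi_z\otimes\pi_i$ and $\pi_z\otimes\pi_t$, $t\in T_i$. By (b) and Lemma~\ref{lrankone}(ii), $F$ is a union of classes $[z]_i$. Hence both inclusions are equalities.
\ep

\bp[Proof of Theorem~\ref{ttop}] The formula for the closure of $y\cdot S$ holds for any continuous action of a compact group. As $X$ has finitely many $T$-orbits, the topology is determined by the closures of points. Rules (i) and (ii) reduce a question about $x$ to questions about points $x'$ with $\ell(w_{x'})<\ell(w_x)$. So it suffices to prove the three rules for every $q$.

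(i) By (c), the condition $x*i\subset\overline{[y]_i}$ means that $\bar y$ meets $[x]_i$. This is clearly necessary for $x\in\bar y$. Conversely, suppose that it holds. By (b), any closed set that meets $[x]_i$ also meets $x\cdot T_i$. If $\theta_y\alpha_i=\alpha_i$, then $y$ is fixed by $T_i$, and therefore $x\in\bar y$. Otherwise $y'*i=\{y\}$ for some $y'\in[y]_i$. By (c) the closure of $y'$ also meets $[x]_i$, hence it meets $x\cdot T_i$. Then $x\in\bar y$ by~(d).

(ii) Necessity follows from (d). Conversely, let $x\cdot n_i\in\overline{y*i}$. By (d) we have $x\cdot n_i\in\langle z\rangle_i$ for some $z\in\bar y\cap[x]_i$. If $i$ is an ascent of $z$, then $x\cdot n_i=z\cdot n_i$ and $x=z$. Otherwise $x\in\bar z$ by~(i). In both cases $x\in\bar y$.

(iii) Let $x\in\bar y$, and let $I$ be the set of ascents of $x$. By assumption they are all real, and they are ascents of $y$. The involution $\theta_x$ equals $-1$ on the span of the $\alpha_i$, $i\in I$, and maps the other simple roots to positive roots. So the positive roots that $w_x$ makes negative are exactly those in this span. Thus $w_x$ is the longest element of the parabolic subgroup $W_I$. For $l\notin I$, (a) gives $\omega_l=w_x\omega_l\le w_y\omega_l$. Hence $w_y$ fixes $\omega_l$, and $w_y\in W_I$. Since $w_y\alpha_i<0$ for all $i\in I$, we get $w_y=w_x$, and $x=y$ by (a).
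\ep

\section{K-theory}\label{s6}

Recall that $\Gamma$ is the algebra of continuous sections of the field $(C(K_q\backslash G_q))_{q\in[a,1]}$.

\begin{theorem}\label{tKK}
For every $q\in[a,1]$ the evaluation map $\Gamma\to C(K_q\backslash G_q)$ is a KK-equivalence. In particular, $C(K_q\backslash G_q)$ is canonically KK-equivalent to $C(K\backslash G)$ for all $q\in(0,1)$.
\end{theorem}

Fix $x\in X$. By Lemma~\ref{lrankone}(iii) there are $t\in T$ and a word $(i_1,\dots,i_n)$ for which there exists a \emph{chain} ending at $x$, by which we mean a sequence
$$
y_0=x_0\cdot t,\qquad y_l\in y_{l-1}*i_l\quad(1\le l\le n).
$$
Keep $t$ and the word fixed, and let $d(y)$ be the number of chains ending at $y$. By \eqref{ewprime} the elements $w_{y_l}$ are the same for all chains, so every initial segment extends to a chain. Thus \eqref{etensor} gives, for $q<1$,
\begin{equation}\label{emult}
(\pi_t\otimes\pi_{i_1}\otimes\dots\otimes\pi_{i_n})|_{B_q}\cong\bigoplus_yd(y)\,\pi_y.
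\end{equation}
The classical counterpart of this representation is the Poisson map
$$
f=f_n\colon D_{i_1}\times\dots\times D_{i_n}\to M,\qquad f(g_1,\dots,g_n)=x_0\cdot tg_1\cdots g_n.
$$

\begin{lemma}\label{ldegree}
If $y\in X$ and $w_y=w_x$, then $f^{-1}(y)$ has exactly $d(y)$ elements.
\end{lemma}

\bp We use induction on $n$, the case $n=0$ being trivial. By Lemma~\ref{lrankone}(i) and \eqref{esat}, the image of $f_{n-1}$ lies in the closure of the union of the leaves $\Sigma_{y_{n-1}}$. By Lemma~\ref{lclos}(a) it meets no leaf $\Sigma_z$ with $w_z=w_x$.

Let $i=i_n$, and suppose $z\cdot g=y$ with $g\in D_i$ and $z$ in the image of $f_{n-1}$. Then $z\in y\cdot G_i$. By Lemma~\ref{lrankone}, the points of $y\cdot G_i$ outside the leaves just excluded belong to $X$, have ascent~$i$, and have the same class in $W$ as $y_{n-1}$. For such a point $z$ the equation $z\cdot g=y$ has one solution $g\in D_i$ if $y\in z*i$, and none otherwise. So $|f_n^{-1}(y)|$ is the sum of the numbers $|f_{n-1}^{-1}(z)|$ over all $z$ with $y\in z*i$, which is the recursion for the number of chains.
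\ep

\begin{proposition}\label{pleaf}
The evaluation map from $\Gamma_x$ to each of its fibers is an isomorphism in K-theory.
\end{proposition}

\bp For $q<1$ let $p_q\in\mathbb K(H_x)$ be the projection onto the vacuum vector. By Lemma~\ref{lvac} it is the spectral projection of $a_\rho/r_\rho$ for the eigenvalue $1$, and the rest of the spectrum lies in $[0,q^\delta]$. Since $r_\rho$ is continuous in $q$, the section $(1-q)p_q$ belongs to the kernel of $ev_1\colon\Gamma_x\to C_0(\Sigma_x)$. It generates a full hereditary subalgebra of this kernel isomorphic to $C_0[a,1)$. So $ev_1$ is an isomorphism in K-theory. The leaf $\Sigma_x$ is a contractible symplectic manifold. By Poincar\'e duality $K_1(C_0(\Sigma_x))=0$, and $K_0(C_0(\Sigma_x))\cong\Z$ is generated by the Bott class of a small ball around $x$. Hence, for $q<1$, the map
$$
ev_{q*}\colon K_0(\Gamma_x)\cong\Z\to K_0(\mathbb K(H_x))=\Z
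$$
is multiplication by an integer $e$. We have to show that $e=\pm1$.

Let $(C(\bar\DD_q))_q$ be the continuous field of quantum disks \cite[Sections~3 and~5]{NT}. Its fibers are $\TT$ for $q<1$ and the algebra of continuous functions on the closed disk for $q=1$. Let $C_0(\DD_q)$ be the kernel of the boundary map to $C(\T)$. The homomorphisms $\pi_t\otimes\pi_{i_1}\otimes\dots\otimes\pi_{i_n}$ define a morphism $\Psi$ from $(B_q)_q$ to the continuous field $(\bigotimes_lC(\bar\DD_{q_{i_l}}))_q$. For $q=1$ it is the pull-back by the extension of $f$ to the closed disks. Let $E$ be the algebra of continuous sections of $(\bigotimes_lC_0(\DD_{q_{i_l}}))_{q\in[a,1]}$. All evaluation maps of $E$ are KK-equivalences by \cite[Lemma~6.4]{NT}.

Let $w_x=w_k$. By \eqref{emult}, $\Psi$ kills $J_{k-1}$ and maps $J_k$ into $E$, and the resulting map $J_k/J_{k-1}\to E$ factors through the finite direct sum $\bigoplus_{d(y)>0}\Gamma_y$. Indeed, each of these statements asserts the vanishing of certain continuous sections. They vanish for $q<1$, and hence for $q=1$. We thus obtain a $C[a,1]$-linear homomorphism $\Psi_x\colon\Gamma_x\to E$.

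For $q<1$ the fiber of $\Psi_x$ is an embedding $\mathbb K(H_x)\to\mathbb K((\ell^2)^{\otimes n})$ of multiplicity $d(x)$. So $\Psi_{x*}\colon\Z\to\Z$ is multiplication by $\pm e\,d(x)$.

For $q=1$ it maps a function on $\Sigma_x$ to its pull-back to $V=f^{-1}(\Sigma_x)$, extended by zero. As the result always lies in $C_0(D_{i_1}\times\dots\times D_{i_n})$, the set $V$ is open and $f\colon V\to\Sigma_x$ is proper. A Poisson map to a symplectic manifold is a submersion. By Lemma~\ref{ldegree} the fiber over $x$ is finite and nonempty, so $f\colon V\to\Sigma_x$ is a $d(x)$-fold covering. It is a local symplectomorphism, so it preserves orientation. The Bott class therefore pulls back to $d(x)$ times the Bott class, and $\Psi_{x*}$ is multiplication by $\pm d(x)$. Since $d(x)\ne0$, we get $e=\pm1$.
\ep

\bp[Proof of Theorem~\ref{tKK}] Fix $q$, and let $I_x\subset\Gamma_x$ be the kernel of the evaluation at $q$. By Proposition~\ref{pleaf}, $K_*(I_x)=0$. The algebra $\operatorname{Ind}_{T_x}^TI_x$ consists of the sections of a locally trivial bundle over a torus with fiber $I_x$, so its K-theory vanishes by the Mayer--Vietoris sequence. By Lemma~\ref{lind}, the kernel of $\Gamma\to B_q$ has a finite composition series whose subquotients are finite direct sums of such algebras. Hence $\Gamma\to B_q$ is an isomorphism in K-theory. Both algebras are separable and of type~I, so by the universal coefficient theorem~\cite{RoS} this map is a KK-equivalence.
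\ep

\end{document}
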